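\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\sums}{\sideset{}{^*}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Global existence near the Kirchhoff-Poho\v{z}aev equation]{Almost sure global existence for large data near the Kirchhoff-Poho\v{z}aev equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

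\begin{abstract}
We study Kirchhoff-type equations on the torus $\T^n$. Global existence for large Sobolev data is known for Poho\v{z}aev's nonlinearity $(1+cy)^{-2}$, which is integrable. We prove that, for almost every datum, global existence survives the loss of integrability. For every nonlinearity in a fixed $C^2$ neighborhood of Poho\v{z}aev's with $c>0$, almost every datum of negative energy in $H^s\times H^{s-1}$, $s\geq2$, generates a global solution. There is no restriction on the Sobolev norm of the datum, and the size of the neighborhood is an absolute constant. The result follows from a deterministic criterion: a solution is global if the conserved momenta of its Fourier modes satisfy a polynomial \emph{lower} bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem for the Kirchhoff-type equation
\begin{equation}\label{K}
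\partial_{tt}u-f\Big(\int_{\T^n}|\nabla u|^2dx\Big)\Delta u=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,v_0),
\end{equation}
where $f:[0,\infty)\to(0,\infty)$ is of class $C^2$ and $(u_0,v_0)\in H^s\times H^{s-1}$. The problem is locally well-posed for $s\geq3/2$, while the energy controls only the case $s=1$. The question of global existence goes back to Bernstein \cite{Ber}.

There is one nontrivial family of nonlinearities for which the answer is known to be positive. Set
\[
\psi:=f^{-1/2},\qquad Q:=\|\nabla u\|_{L^2}^2,\qquad P:=\int_{\T^n}\nabla u\cdot\nabla\partial_tu\,dx .
\]
Poho\v{z}aev \cite{Poh} found the identity
\begin{equation}\label{poho}
\frac{d}{dt}\Big(\psi(Q)\|\nabla\partial_tu\|_{L^2}^2+\frac{\|\Delta u\|_{L^2}^2}{\psi(Q)}-\psi'(Q)P^2\Big)=-2\psi''(Q)P^3 .
\end{equation}
For $\psi(y)=1+cy$ with $c>0$ this is a conservation law, and it makes all $H^2\times H^1$ solutions global. The corresponding equation is the Kirchhoff-Poho\v{z}aev equation. Haus and Marrocco \cite{HM} computed the first two steps of its normal form, looking for a dynamical reason for this exceptional behavior. The equation has since been shown to have an integrable structure \cite{CKV,BHMP1,BHMP2}.

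It is natural to ask whether global existence is an accident of integrability. If $\psi''$ has size $\eps\neq0$, then \eqref{poho} controls a large solution only for times of order $\eps^{-1}$. The aim of this paper is to show that \emph{almost every} solution nevertheless exists for all time. To our knowledge, this is the first global existence theorem on a compact domain that covers almost all large Sobolev data for an open set of nonlinearities.

\subsection{Main results}
We measure the distance from Poho\v{z}aev's nonlinearity as follows. We say that $f$ satisfies \eqref{hyp} if there are $c>0$ and $R\in(0,\infty]$ such that
\begin{equation}\label{hyp}\tag{$\mathrm P_\eps$}
|\psi'(y)-c|\leq\eps c,\qquad|\psi(y)\psi''(y)|\leq\eps c^2\qquad\text{for }0\leq y<R .
\end{equation}
For example, $f(y)=(1+y+\delta\log(1+y))^{-2}$ satisfies \eqref{hyp} with $R=\infty$ when $\delta$ is small. So does $f(y)=(1+y)^{-a}$, with any given finite $R$, when $a$ is close to $2$.

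Let $X^s:=H^s_0(\T^n,\R)\times H^{s-1}_0(\T^n,\R)$, where the subscript denotes zero mean. We normalize the Hamiltonian and define the set of data of negative energy by
\begin{equation}\label{ham}
H(u,v):=\frac12\|v\|_{L^2}^2-\frac12\int_{Q}^{R}f(y)\,dy,\qquad\cU^s:=\{(u,v)\in X^s:\ H(u,v)<0\}.
\end{equation}
The set $\cU^s$ is open and unbounded in $X^s$. If $R=\infty$, it consists of the data for which the energy gives an a priori bound on $Q$, and it contains a neighborhood of $(u,0)$ for every $u\in H^s_0$.

Every equation of the form \eqref{K} conserves the momenta
\begin{equation}\label{Mj}
M_j:=j\,\Im(\bar u_jv_j),\qquad j\in\Z^n\setminus\{0\},
\end{equation}
where $u_j,v_j$ are the Fourier coefficients of $u$ and $v=\partial_tu$ (see \cite[Section 2.3]{HM}). We call a datum \emph{$\nu$-nondegenerate} if there are $K\geq1$ and $\gamma>0$ such that
\begin{equation}\label{ND}
\sum_{k\leq|j|\leq k+K}|M_j|\geq\gamma(1+k)^{-\nu}\qquad\text{for all }k\geq0 .
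\end{equation}

Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $\eps_0\in(0,1/20]$ with the following property. Let $n\geq1$ and $\nu\geq s\geq2$, and let $f$ satisfy \eqref{hyp} with $\eps\nu\leq\eps_0s$. Then, for every $\nu$-nondegenerate datum $(u_0,v_0)\in\cU^s$, problem \eqref{K} has a unique global solution
\[
u\in C^0(\R,H^s_0)\cap C^1(\R,H_0^{s-1}).
\]
\end{theorem}

\begin{remark}
The smallness of $\eps$ does not depend on the dimension, on the norm of the datum, or on $K$ and $\gamma$. No nonresonance condition is imposed. Moreover, \eqref{ND} is a lower bound: the only upper bound on the high modes is that the datum belongs to $X^s$.
\end{remark}

Theorem \ref{main} has two consequences.

\medskip\noindent{\bf Almost all data are global.} The exceptional set is negligible for a large class of Gaussian measures.

\begin{theorem}\label{gauss}
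Let $s\geq2$ and let $f$ satisfy \eqref{hyp} with $\eps\leq\eps_0/6$. Let $\mu$ be a Gaussian measure on $X^s$, with arbitrary mean, under which the real Fourier coefficients of $u$ and $v$ are independent. Suppose that the coefficient of $\cos(lx_1)$ in $u$ and that of $\sin(lx_1)$ in $v$ have standard deviation at least $al^{-2s}$, for some $a>0$ and all large $l$. Then $\mu$-almost every datum in $\cU^s$ generates a global solution.
\end{theorem}

This applies to the usual centered measures in which the modes of $u$ and $v$ have standard deviations $|j|^{-\sigma}$ and $|j|^{1-\sigma}$, for any $\sigma\geq n+2$; take $s=\sigma-(n+1)/2$. There is also a formulation that does not single out a measure. A Borel set $\mathcal N\subset X^s$ is \emph{Haar null}, or shy, if some Borel probability measure vanishes on all its translates \cite{HSY}.

\begin{corollary}\label{shy}
Let $s\geq2$ and let $f$ satisfy \eqref{hyp} with $\eps\leq\eps_0/6$. The data in $\cU^s$ whose solution is not global are contained in a Haar null subset of $X^s$.
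\end{corollary}

\medskip\noindent{\bf Small energy.} Near the origin, one condition on the Taylor expansion of $f$ is enough. It says that the coefficient on the right-hand side of \eqref{poho} vanishes at $Q=0$.

\begin{corollary}\label{small}
Suppose that $f'(0)<0$ and $2f(0)f''(0)=3f'(0)^2$. There is $\delta>0$ such that, for every $s\geq2$, all data in $X^s$ with $\|\nabla u_0\|_{L^2}+\|v_0\|_{L^2}<\delta$ generate global solutions, except for a subset of a Haar null set.
\end{corollary}

\begin{remark}
The criterion is easy to verify. Let $\eps\leq\eps_0/2$ and $U:=\sum_{l\geq1}l^{-3}\cos(lx_1)$, and let $(u_0,v_0)$ be \emph{any} smooth datum of negative energy. For small $\delta\neq0$, the datum $(u_0+\delta U,v_0+\delta\partial_{x_1}U)$ belongs to $\cU^2$ and is $4$-nondegenerate. Its solution is therefore global.
\end{remark}

\begin{remark}
The proof does not use the discreteness of the spectrum. Theorem \ref{main} holds on $\R^n$, with the sums over frequencies replaced by integrals, in \eqref{ND} and in the proof.
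\end{remark}

\begin{remark}
We do not treat increasing nonlinearities, such as the classical $f(y)=1+y$. The sign of $f'$ is used in Lemma \ref{inv}, and the smallness of $\eps$ in Proposition \ref{barrier}. Nor do we treat data of nonnegative energy, or data that violate \eqref{ND}, such as odd or $C^\infty$ data.
\end{remark}

\subsection{Historical background}
Local well-posedness in $H^{3/2}\times H^{1/2}$ was established in general form by Arosio and Panizzi \cite{AP}. For general $f$, global existence is known for analytic data \cite{Ber,AS}, for quasi-analytic data \cite{Nis}, and for data with spectral gaps \cite{Man,GG2}. These results require the Fourier coefficients to be very small on long ranges of frequencies, which is the opposite of \eqref{ND}. On $\R^n$, dispersion gives global existence for small decaying data \cite{GH,DS}. We refer to \cite{GG1} for a survey.

A positive answer for all Sobolev data was announced in \cite{Ann}. Later works, including \cite{HM}, still treat the question as open, and we do not use that announcement. In the opposite direction, Ghisi and Gobbino proposed a blow-up mechanism based on the transfer of energy between modes \cite{GG3}. They have recently constructed a blow-up counterexample in the class of Kirchhoff equations; see \cite{GG4} for the precise setting.

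On tori, normal forms give long but finite lifespans for small data. See Baldi and Haus \cite{BH1,BH2}, Liu and Xiang \cite{LX}, and \cite{HM}.

For the Kirchhoff-Poho\v{z}aev equation itself, Boiti and Manfrin \cite{BM} found conservation laws of every order. Campos, Killip and Visan \cite{CKV} used such laws to obtain a priori bounds and equicontinuity. Bambusi, Haus, Marrocco and Procesi proved the integrability of the finite-dimensional restrictions on the circle \cite{BHMP1} and found a Lax pair \cite{BHMP2}. These results rely on $\psi''$ being exactly zero.

\subsection{Strategy of the proof}
Along a given solution, all Fourier modes solve the linear equation $\ddot w+k^2f(Q(t))w=0$, each with its own frequency $k$. A singularity can form only if this equation strongly amplifies higher and higher frequencies. We show that the amplification stops at a finite frequency.

\medskip\noindent\textbf{Momenta bound the amplification.}
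A mode with nonzero momentum carries two independent solutions of the linear equation. Hence \eqref{ND} and the conservation of energy bound the fundamental matrix by $Ck^\nu$ on a relatively dense set of frequencies. A classical sampling argument \cite{Boas} extends the bound to all $k$.

\medskip\noindent\textbf{The amplification bounds the tension.}
At imaginary frequencies this bound becomes an estimate on the oscillations of $f(Q(t))$. This is an elementary instance of the Szeg\H{o}-type trace formulas for strings, as in Bessonov and Denisov \cite{BD}. Let $V$ be the logarithmic rate of change of the tension, suitably normalized. As long as the modes above $3\lambda$ are negligible, we obtain $\int V^2\lesssim\nu\lambda\log\lambda$.

\medskip\noindent\textbf{An almost invariant for the higher modes.}
For a frequency $k$ above all the active modes, we construct a positive quadratic form on the solutions of the linear equation. When $\eps=0$ it is an invariant of Ermakov-Lewis type \cite{Lew}, and its determinant plays the role of a generating function of conservation laws (compare \cite{CKV,BHMP1}). When $\eps\neq0$, we show that its variation is essentially \emph{quadratic} in $V$. The logarithm of the amplification is then of order $\eps\lambda^{-1}\int V^2\lesssim\eps\nu\log\lambda$. This costs only $O(\eps\nu)$ derivatives, which the datum can afford.

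\medskip\noindent\textbf{The barrier.}
The last estimate degenerates when the active modes come close to $k$. We decompose time according to their distance from a frequency $\kappa$, and we average over $\kappa\in[2\lambda,3\lambda]$. This produces a frequency that is never crossed.

\section{Functional setting and Hamiltonian formalism}\label{sec2}
In this section we fix the notation and record what the classical conservation laws give. Replacing $u$ by $\sqrt c\,u$ and $f(y)$ by $f(y/c)$, we assume from now on that $c=1$ in \eqref{hyp}. We also assume $\eps\leq1/20$.

\subsection{Sobolev spaces and Fourier expansions}
We write $u=(2\pi)^{-n/2}\sum_{j\neq0}u_je^{ij\cdot x}$ and $\|u\|_s^2=\sum|j|^{2s}|u_j|^2$, where $|j|$ is the Euclidean norm. We mostly use the real orthonormal basis $(e_\alpha)$, formed by the normalized functions $\cos(j\cdot x)$ and $\sin(j\cdot x)$, one pair for each $\pm j\neq0$. Let $k_\alpha=|j|$ be the frequency of $e_\alpha$, and let $u_\alpha,v_\alpha\in\R$ be the coefficients of $u,v$. Equation \eqref{K} reads
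\begin{equation}\label{modes}
\ddot u_\alpha+\frac{k_\alpha^2}{p^2}u_\alpha=0,\qquad p:=\psi(Q),\qquad Q=\sum_\alpha k_\alpha^2u_\alpha^2 .
\end{equation}

\subsection{Local theory and energy}
We use the following result of \cite{AP}. Every datum in $X^{3/2}$ generates a unique maximal solution $(u,\partial_tu)\in C^0([0,T_*),X^{3/2})$. If $T_*<\infty$, its $X^{3/2}$ norm is unbounded on $[0,T_*)$. The function $Q$ is $C^1$ along the solution, and $H$ is conserved. Higher regularity persists up to $T_*$, as one also sees from \eqref{IB} below.

\begin{lemma}\label{energy}
If $H(u_0,v_0)<0$, there is $Q_*<R$ such that, along the solution,
\[
Q\leq Q_*,\qquad \frac Qp+p\|v\|_0^2\leq\frac{11}5 .
\]
\end{lemma}

\begin{proof}
We have $\int_Q^Rf\geq-2H>0$, while $\int_y^Rf\to0$ as $y\to R$. This gives the first bound. Since $\psi'\geq1-\eps$ on $[0,R)$, we have $p\geq(1-\eps)Q$ and
\[
\|v\|_0^2\leq\int_Q^R\frac{dy}{\psi^2}\leq\frac1{1-\eps}\int_Q^R\frac{\psi'}{\psi^2}\,dy\leq\frac1{(1-\eps)p}.
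\]
The second bound follows, because $2/(1-\eps)\leq11/5$.
\end{proof}

In particular, $p$ is bounded above and away from zero.

\subsection{First integrals}
Let $\alpha,\beta$ be the indices of $\cos(j\cdot x)$ and $\sin(j\cdot x)$. From \eqref{Mj},
\begin{equation}\label{wron}
|M_j|=\frac{|j|}2\,|u_\alpha v_\beta-u_\beta v_\alpha| .
\end{equation}
The expression inside the last absolute value is the Wronskian of two solutions of the same equation \eqref{modes}, so it is constant. Hence \eqref{ND} is preserved by the flow, with the same $K$ and $\gamma$.

\section{Preliminary transformations}\label{sec3}
The purpose of this section is to rewrite \eqref{modes} as a first order system with constant frequencies.

From here until the end of the proof of Theorem \ref{main}, we fix a $\nu$-nondegenerate datum in $\cU^s$, with $\nu\geq s\geq2$, and we \emph{assume for contradiction that $T_*<\infty$}. The letter $C$ denotes absolute constants. The letter $C_*$ denotes constants that may depend on $f,s,\nu,K,\gamma$ and on the solution, but on nothing else.

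\subsection{Change of time and complex variables}
Choose $t_0<T_*$ so close to $T_*$ that the new time $\tau:=\int_{t_0}^tp^{-1}dt'$ ranges over an interval $[0,\tau_\infty)$ with
\begin{equation}\label{short}
\tau_\infty\leq\frac1{4K}\leq1 .
\end{equation}
A prime on a function of time denotes $d/d\tau$. Define
\begin{gather*}
\ell:=\tfrac12\log p,\qquad V:=\ell',\qquad m:=\frac2{\psi'(Q)},\\
z_\alpha:=\sqrt{\frac{k_\alpha}p}\,u_\alpha+i\sqrt{\frac p{k_\alpha}}\,v_\alpha,\qquad I_\alpha:=|z_\alpha|^2,\qquad B_\alpha:=z_\alpha^2 .
\end{gather*}
The function $V$ is continuous on $[0,\tau_\infty)$. The sum $\sum k_\alpha^{2s-1}I_\alpha$ is comparable to the square of the $X^s$ norm.

\begin{lemma}\label{struct}
One has $z_\alpha'=-ik_\alpha z_\alpha-V\bar z_\alpha$, and therefore
\begin{equation}\label{IB}
I_\alpha'=-2V\Re B_\alpha,\qquad B_\alpha'=-2ik_\alpha B_\alpha-2VI_\alpha .
\end{equation}
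Moreover,
\begin{equation}\label{self}
mV=\sum_\alpha k_\alpha^2\Im B_\alpha,\qquad\sum_\alpha k_\alpha I_\alpha\leq\frac{11}5 .
\end{equation}
Finally, $m=\mm(\ell)$ for a $C^1$ function $\mm$, defined on an interval containing $[\inf\ell,\sup\ell]$, which satisfies
\begin{equation}\label{mbounds}
\frac{19}{10}\leq\mm\leq\frac{11}5,\qquad\sup\mm-\inf\mm\leq5\eps,\qquad\Big|\frac{d\mm}{d\ell}\Big|\leq5\eps .
\end{equation}
\end{lemma}

\begin{proof}
The equation for $z_\alpha$ follows from \eqref{modes} and $d/d\tau=p\,d/dt$. Next,
\[
V=\frac{\dot p}2=\psi'(Q)\sum k_\alpha^2u_\alpha v_\alpha,\qquad\Im B_\alpha=2u_\alpha v_\alpha,
\]
which gives the identity in \eqref{self}. The inequality is Lemma \ref{energy}. The map $Q\mapsto\ell$ is a diffeomorphism of $[0,Q_*]$ onto its image, and $d\mm/d\ell=-4\psi\psi''/(\psi')^3$. Thus \eqref{mbounds} follows from \eqref{hyp}.
\end{proof}

The Kirchhoff-Poho\v{z}aev equation is the case in which $m$ is constant.

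\subsection{Test modes}
For $k\in\C$, let $\Phi(\tau,k)$ be the fundamental matrix of
\begin{equation}\label{test}
\xi'=-V\xi+k\eta,\qquad\eta'=V\eta-k\xi,\qquad\text{with }\Phi(0,k)=\mathrm{Id}.
\end{equation}
It is entire in $k$. The Hermitian part of the coefficient matrix has norm at most $|V|+|\Im k|$. Hence, for $\tau_1\leq\tau_2$,
\begin{equation}\label{gron}
\|\Phi(\tau_2,k)\|\leq\|\Phi(\tau_1,k)\|\exp\int_{\tau_1}^{\tau_2}\big(|V|+|\Im k|\big).
\end{equation}
The change $\eta\mapsto-\eta$ shows that $\|\Phi(\tau,-k)\|=\|\Phi(\tau,k)\|$.

For real $k>0$, a \emph{test mode} of frequency $k$ is a function $z=\xi+i\eta$, where $(\xi,\eta)$ is a nonzero real solution of \eqref{test}. The functions $I=|z|^2$ and $B=z^2$ satisfy \eqref{IB} with $k$ in place of $k_\alpha$. Each $z_\alpha$ evolves by $\Phi(\tau,k_\alpha)$.

For an interval $\cT\subset[0,\tau_\infty)$ and $\tau\in\cT$, let $\delta_\cT(\tau)$ be the distance from $\tau$ to the endpoints of $\cT$. Let $V^*_\cT$ be the uncentered Hardy-Littlewood maximal function of $(|V|+1)\mathbf 1_\cT$. Then
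\begin{equation}\label{HL}
\begin{gathered}
\Big|\int_\tau^{\tau+\sigma}(|V|+1)\Big|\leq|\sigma|V^*_\cT(\tau)\quad\text{for }|\sigma|\leq\delta_\cT(\tau),\\
\|V_\cT^*\|_{L^2(\cT)}\leq C\big(\|V\|_{L^2(\cT)}+1\big).
\end{gathered}
\end{equation}

\section{A priori estimates: first step}\label{sec4}
In this section we use the nondegeneracy of the datum to bound the oscillations of the tension. The main result is the following.

\begin{proposition}\label{trace}
For every $\omega>0$ there is a $C^1$ function $h_\omega$ on $[0,\tau_\infty)$ such that
\begin{equation}\label{ricc}
V=h_\omega'+\omega\sinh2h_\omega,\qquad\inf\ell\leq\ell-h_\omega\leq\sup\ell,
\end{equation}
and such that $\rho_\omega:=\cosh2h_\omega-1$ satisfies
\begin{equation}\label{budget0}
\omega\int_0^{\tau_\infty}\rho_\omega\,d\tau\leq\nu\log(1+\omega)+C_* .
\end{equation}
\end{proposition}

One may think of $\ell-h_\omega$ as $\ell$ smoothed at the time scale $1/\omega$. We start with a bound on the fundamental matrix.

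\begin{lemma}\label{poly}
For all $\tau<\tau_\infty$ and $\omega>0$, one has $\|\Phi(\tau,i\omega)\|\leq C_*(1+\omega)^\nu e^{\omega\tau}$.
\end{lemma}

\begin{proof}
Let $Z_j$ be the real $2\times2$ matrix whose columns are $z_\alpha,z_\beta\in\C\simeq\R^2$, with $\alpha,\beta$ as in \eqref{wron}. Then
\[
Z_j(\tau)=\Phi(\tau,|j|)Z_j(0),\qquad|\det Z_j|=\frac{2|M_j|}{|j|},\qquad\|Z_j\|^2\leq I_\alpha+I_\beta .
\]
Multiply the first identity on the right by the adjugate of $Z_j(0)$, which has the same norm as $Z_j(0)$. By the Cauchy-Schwarz inequality and \eqref{self},
\[
\sum_j|M_j|\,\|\Phi(\tau,|j|)\|\leq\sum_j\frac{|j|}2\|Z_j(\tau)\|\,\|Z_j(0)\|\leq3 .
\]
By \eqref{ND} and the symmetry in $k$, the set
\[
\Gamma:=\big\{k\in\R:\ \|\Phi(\tau,k)\|\leq3\gamma^{-1}(1+|k|)^\nu\big\}
\]
comes within distance $K$ of every real number.

Fix $k_0\in\R$ and an entry $\phi(k)$ of $\Phi(\tau,k)$. Let $q:=\lceil\nu\rceil$ and $b:=1/(4Kq)$, and set
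\[
g(k):=\phi(k)\Big(\frac{\sin b(k-k_0)}{b(k-k_0)}\Big)^q .
\]
By \eqref{gron} and \eqref{short}, $g$ is bounded on $\R$ and has exponential type at most $1/(2K)$. Bernstein's inequality \cite[Chapter 11]{Boas} gives $\sup_\R|g'|\leq(2K)^{-1}\sup_\R|g|$. Therefore
\[
\sup_\R|g|\leq\sup_\Gamma|g|+\tfrac12\sup_\R|g| .
\]
Since $(1+|k|)^\nu\leq(1+|k_0|)^\nu(1+|k-k_0|)^\nu$, we have $\sup_\Gamma|g|\leq C_*(1+|k_0|)^\nu$. Hence $|\phi(k_0)|=|g(k_0)|\leq C_*(1+|k_0|)^\nu$ for every real $k_0$.

Finally, $\phi(k)e^{i\tau k}(k+i)^{-\nu}$ is holomorphic and, by \eqref{gron}, bounded in the upper half-plane. By the Phragm\'en-Lindel\"of principle, it is bounded there by its supremum on $\R$, which is at most $C_*$. Evaluating at $k=i\omega$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trace}]
Take $k=i\omega$ in \eqref{test}, with $\xi(0)=1$ and $\eta(0)=-i$, and put $\zeta:=i\eta$. Then
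\[
\xi'=-V\xi+\omega\zeta,\qquad\zeta'=V\zeta+\omega\xi,\qquad\xi(0)=\zeta(0)=1,
\]
so $\xi$ and $\zeta$ are positive. The function $h_\omega:=\frac12\log(\zeta/\xi)$ satisfies
\[
h_\omega'=V-\omega\sinh2h_\omega,\qquad\tfrac12\big(\log(\xi\zeta)\big)'=\omega\cosh2h_\omega .
\]
The second identity gives
\[
\omega\int_0^\tau\rho_\omega=\tfrac12\log(\xi\zeta)-\omega\tau\leq\log\|\Phi(\tau,i\omega)\|-\omega\tau,
\]
and \eqref{budget0} follows from Lemma \ref{poly}.

The function $\ell-h_\omega$ starts at $\ell(0)$ and has derivative $\omega\sinh2h_\omega$. It increases when it is below $\ell$ and decreases when it is above $\ell$. It therefore stays in $[\inf\ell,\sup\ell]$.
\end{proof}

From now on $\lambda$ is a large parameter, and
\[
L:=\nu\log\lambda .
\]
By \eqref{ricc}, $|h_\omega|\leq C_*$. For $\lambda$ large enough, depending on the solution, we thus have
\begin{equation}\label{budget}
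|h_\omega|\leq L,\qquad\int_0^{\tau_\infty}\rho_\omega\leq\frac{2L}\omega\qquad\text{for }0<\omega\leq\lambda .
\end{equation}
We shall also use the elementary inequalities
\begin{equation}\label{elem}
h_\omega^2\leq\rho_\omega,\qquad|\sinh2h_\omega|\leq\rho_\omega+\sqrt{2\rho_\omega}.
\end{equation}

When the high modes are negligible, $V$ is essentially band-limited, and \eqref{budget} controls its full $L^2$ norm.

\begin{lemma}\label{L2}
Let $\lambda$ be large and $\tau_*<\tau_\infty$. If $\sum_{k_\alpha>3\lambda}k_\alpha^2I_\alpha\leq1$ on $\cT:=[0,\tau_*]$, then
\[
\int_0^{\tau_*}V^2\,d\tau\leq C\lambda L .
\]
\end{lemma}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L^2(\cT)$. Let $W:=\sum_{k_\alpha\leq3\lambda}k_\alpha^2\Im B_\alpha$. By \eqref{self},
\[
|W-mV|\leq1,\qquad|W|\leq\sum_{k_\alpha\leq3\lambda}k_\alpha^2I_\alpha\leq C\lambda .
\]
We first estimate $W'$. Fix $\tau\in\cT$ and consider the free evolution
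\[
W^\circ(\sigma):=\sum_{k_\alpha\leq3\lambda}k_\alpha^2\Im\big(e^{-2ik_\alpha\sigma}B_\alpha(\tau)\big),\qquad\sigma\in\R .
\]
It satisfies $|W^\circ|\leq C\lambda$. By \eqref{IB}, $W'(\tau)=(W^\circ)'(0)$. By Duhamel's formula and \eqref{HL},
\[
|W^\circ(\sigma)-W(\tau+\sigma)|\leq C\lambda|\sigma|V^*_\cT(\tau)\qquad\text{for }|\sigma|\leq\delta_\cT(\tau).
\]
Fix a Schwartz function $\chi$ with $\int\chi(\sigma)e^{ia\sigma}d\sigma=ia$ for $|a|\leq6$. The frequencies of $W^\circ$ lie in $[-6\lambda,6\lambda]$, so
\[
W'(\tau)=\lambda^2\int_\R\chi(\lambda\sigma)W^\circ(\sigma)\,d\sigma .
\]
Split the integral at $|\sigma|=\delta_\cT(\tau)$, and use $|W|\leq C(|V|+1)$ in the inner part. This gives
\[
|W'(\tau)|\leq C\lambda V^*_\cT(\tau)+\frac{C\lambda^2}{1+\lambda\delta_\cT(\tau)},\qquad\text{whence}\qquad\|W'\|\leq C\big(\lambda\|V\|+\lambda^{3/2}\big).
\]
Now use \eqref{ricc} with $\omega=\lambda$ and integrate by parts. By \eqref{budget} and \eqref{elem},
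\begin{align*}
\int_\cT WV&=\big[Wh_\lambda\big]_0^{\tau_*}-\int_\cT W'h_\lambda+\lambda\int_\cT W\sinh2h_\lambda\\
&\leq C\lambda L+C\big(\|W'\|+\lambda\|W\|\big)\sqrt{L/\lambda}\\
&\leq C\lambda L+C\|V\|\sqrt{\lambda L}.
\end{align*}
The left-hand side is at least $\|V\|^2-\|V\|$. Since $\|V\|$ is finite, the claim follows.
\end{proof}

\section{A priori estimates: second step}\label{sec5}
In this section we control a test mode whose frequency lies above the active modes. Fix a cutoff $k_*>0$ and a test mode of frequency $k>k_*$, with the associated $I$ and $B$. Let $\sum^*$ denote the sum over $k_\alpha\leq k_*$, and define
\begin{equation}\label{Jdef}
\begin{aligned}
J_0&:=m+\frac12\sums k_\alpha^2\Big(\frac{I_\alpha}{k-k_\alpha}-\frac{I_\alpha}{k+k_\alpha}\Big),\\
J&:=\frac12\sums k_\alpha^2\Big(\frac{B_\alpha}{k-k_\alpha}-\frac{\bar B_\alpha}{k+k_\alpha}\Big),\\
E&:=J_0I-\Re(J\bar B),\qquad D:=\sqrt{J_0^2-|J|^2}.
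\end{aligned}
\end{equation}
Lemma \ref{inv} will show that $E$ and $D$ are positive. For $d>0$ and an interval $\cT$, set
\begin{equation}\label{Sdef}
S_d(\cT):=d\int_\cT\rho_d+\Big(\int_\cT\rho_d\Big)^{1/2}\Big(d+\int_\cT V^2\Big)^{1/2}.
\end{equation}
The main result of the section is the following.

\begin{proposition}\label{step}
Let $d\geq1$ and $k-k_*\geq\sqrt d$. Let $\cT=[\tau_1,\tau_2]\subset[0,\tau_\infty)$, and suppose that
\begin{equation}\label{quiet}
\sum_{k_\alpha>\min\{k_*,\,k-d\}}k_\alpha^2I_\alpha\leq1\qquad\text{on }\cT .
\end{equation}
Then
\[
\Big|\log\frac ED(\tau_2)-\log\frac ED(\tau_1)\Big|\leq C\eps\big(1+S_d(\cT)\big)+8(\tau_2-\tau_1).
\]
\end{proposition}

We begin with the algebraic properties of \eqref{Jdef}. Put $r:=\sum_{k_\alpha>k_*}k_\alpha^2\Im B_\alpha$.

\begin{lemma}\label{inv}
One has
\begin{equation}\label{pos}
J_0-|J|\geq\frac12,\qquad\sums\frac{k_\alpha^2I_\alpha}{k-k_\alpha}\leq2J_0,
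\end{equation}
and
\begin{equation}\label{Jeq}
J_0'=m'-2V\Re J,\qquad J'=-2ikJ-2VJ_0+2r .
\end{equation}
Consequently,
\begin{equation}\label{EDeq}
E'=m'I-2r\Re B,\qquad(D^2)'=2m'J_0-4r\Re J .
\end{equation}
\end{lemma}

\begin{proof}
Since $k_\alpha<k$, \eqref{self} gives $\sum^*k_\alpha^2I_\alpha/(k+k_\alpha)\leq11/10$. As $|B_\alpha|=I_\alpha$,
\[
J_0-|J|\geq m-\sums\frac{k_\alpha^2I_\alpha}{k+k_\alpha},\qquad\sums\frac{k_\alpha^2I_\alpha}{k-k_\alpha}=2(J_0-m)+\sums\frac{k_\alpha^2I_\alpha}{k+k_\alpha}.
\]
Together with $m\geq19/10$, this proves \eqref{pos}. It is here that we need $m$ to be positive, that is, $f'<0$.

The equation for $J_0$ is immediate from \eqref{IB}. For $J$, use \eqref{IB} and
\[
\frac{k_\alpha}{k-k_\alpha}=\frac k{k-k_\alpha}-1,\qquad\frac{k_\alpha}{k+k_\alpha}=1-\frac k{k+k_\alpha}
\]
to obtain
\[
J'=-2ikJ-2\sums k_\alpha^2\Im B_\alpha-2V(J_0-m).
\]
By \eqref{self}, the sum equals $mV-r$, which proves \eqref{Jeq}.

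Thus $(J_0,J)$ solves the same linear system as $(I,B)$, with the forcing term $(m',2r)$. The unforced system preserves the bilinear form $J_0I-\Re(J\bar B)$, and \eqref{EDeq} follows.
\end{proof}

Since $|B|=I$, we deduce from \eqref{pos} that
\begin{equation}\label{comp}
\frac I2\leq(J_0-|J|)I\leq E\leq(J_0+|J|)I\leq2J_0I,\qquad\frac14\leq\frac{J_0}2\leq D^2\leq J_0^2 .
\end{equation}
Define
\[
G:=\frac IE-\frac{J_0}{D^2}.
\]
The quotient $I/E$ lies between $1/(J_0+|J|)$ and $1/(J_0-|J|)$. This interval has midpoint $J_0/D^2$ and half-length $|J|/D^2$. Hence
\begin{equation}\label{Gsize}
|G|\leq\frac{|J|}{D^2}\leq\frac{2|J|}{J_0}\leq2 .
\end{equation}
Under \eqref{quiet} we have $|r|\leq1$ on $\cT$. Then \eqref{EDeq} and \eqref{comp} give
\begin{equation}\label{logED}
\Big|\Big(\log\frac ED\Big)'-m'G\Big|\leq8 .
\end{equation}
Moreover, $|m'|\leq5\eps|V|$ by \eqref{mbounds}. By \eqref{IB}, \eqref{Jeq}, \eqref{EDeq} and \eqref{comp}, the logarithmic derivatives of $I$, $E$, $J_0$ and $D^2$ are all bounded by $C(|V|+1)$. Since $I/E\leq2$ and $J_0/D^2\leq2$, it follows that
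\begin{equation}\label{Gder}
|G'|\leq C(|V|+1)\qquad\text{on }\cT .
\end{equation}

The next lemma shows that $G$ is itself controlled by $V$. Roughly speaking, $J$ oscillates at frequency $2k$ when $V$ is small, whereas its significant terms oscillate at frequencies far from $2k$. So $J$ must then be small.

\begin{lemma}\label{Gsmall}
Under the assumptions of Proposition \ref{step},
\[
d\,\|G\|_{L^2(\cT)}\leq C\big(\|V\|_{L^2(\cT)}+\sqrt d\big).
\]
\end{lemma}

\begin{proof}
Fix $\tau$ in the interior of $\cT$, and write $V^*:=V^*_\cT(\tau)$ and $\sigma_0:=\min\{1/V^*,\delta_\cT(\tau)\}$. Let $|\sigma|\leq\sigma_0$. By \eqref{IB} and \eqref{HL}, $I_\alpha(\tau+\sigma)\leq e^2I_\alpha(\tau)$ for every $\alpha$, and so $J_0(\tau+\sigma)\leq CJ_0(\tau)$. Integrating the equation for $J$ in \eqref{Jeq}, we get
\begin{equation}\label{one}
\big|e^{2ik\sigma}J(\tau+\sigma)-J(\tau)\big|\leq CJ_0(\tau)|\sigma|V^* .
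\end{equation}
On the other hand, define for $\sigma\in\R$
\[
J^\circ(\sigma):=\frac12\sum_{k_\alpha\leq\min\{k_*,\,k-d\}}k_\alpha^2\Big(\frac{e^{-2ik_\alpha\sigma}B_\alpha(\tau)}{k-k_\alpha}-\frac{e^{2ik_\alpha\sigma}\bar B_\alpha(\tau)}{k+k_\alpha}\Big).
\]
By \eqref{pos}, $|J^\circ|\leq2J_0(\tau)$. The modes that appear in $J$ but not in $J^\circ$ contribute at most $1/(k-k_*)\leq d^{-1/2}$ to $J$ on $\cT$, by \eqref{quiet}. For the other modes we apply Duhamel's formula to \eqref{IB} and use \eqref{pos}. This gives, for $|\sigma|\leq\sigma_0$,
\begin{equation}\label{two}
\big|J(\tau+\sigma)-J^\circ(\sigma)\big|\leq CJ_0(\tau)|\sigma|V^*+d^{-1/2}.
\end{equation}

Fix a Schwartz function $\varphi$ with $\int\varphi=1$, whose Fourier transform is supported in $[-1,1]$. All the frequencies of $e^{2ik\sigma}J^\circ(\sigma)$ are at least $2d$. Therefore
\[
J(\tau)=d\int_\R\varphi(d\cdot\sigma)\big(J(\tau)-e^{2ik\sigma}J^\circ(\sigma)\big)\,\mathrm d\sigma .
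\]
For $|\sigma|\leq\sigma_0$ we bound the difference by \eqref{one} and \eqref{two}. For $|\sigma|>\sigma_0$ we bound it by $3J_0(\tau)$. Using \eqref{Gsize} and $J_0\geq1/2$, we obtain
\[
|G(\tau)|\leq C\Big(\frac{V^*}d+\frac1{\sqrt d}+\frac1{1+\sigma_0d}\Big)\leq C\Big(\frac{V_\cT^*(\tau)}d+\frac1{\sqrt d}+\frac1{1+\delta_\cT(\tau)d}\Big).
\]
Taking $L^2$ norms and using \eqref{HL} and $|\cT|\leq1$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
By \eqref{logED} it suffices to estimate $\int_\cT m'G$. Write $m=m^\flat+m^\sharp$, where $m^\flat:=\mm(\ell-h_d)$. This is well defined by \eqref{ricc}. From \eqref{mbounds}, \eqref{ricc} and \eqref{elem},
\[
|m^\sharp|\leq5\eps\min\{1,\sqrt{\rho_d}\},\qquad|(m^\flat)'|\leq5\eps d\big(\rho_d+\sqrt{2\rho_d}\big).
\]
Integrate by parts in the term containing $m^\sharp$, and use $|G|\leq2$:
\begin{align*}
\Big|\int_\cT m'G\Big|&=\Big|\big[m^\sharp G\big]_{\tau_1}^{\tau_2}+\int_\cT(m^\flat)'G-\int_\cT m^\sharp G'\Big|\\
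&\leq C\eps\Big(1+d\int_\cT\rho_d+\Big(\int_\cT\rho_d\Big)^{1/2}\big(d\,\|G\|_{L^2(\cT)}+\|G'\|_{L^2(\cT)}\big)\Big).
\end{align*}
Lemma \ref{Gsmall} and \eqref{Gder} now give the claim.
\end{proof}

\section{Proof of the main results}\label{sec6}
In this section we combine Sections \ref{sec4} and \ref{sec5} to find a frequency that the cascade cannot cross.

Let $\theta:=2s-3\geq1$. Since the solution belongs to $X^s$ at time $t_0$, we may take $\lambda$ so large that
\begin{equation}\label{tail0}
\sum_{k_\alpha>\lambda}k_\alpha^{2+\theta}I_\alpha(0)\leq1 .
\end{equation}
For $\kappa\geq\lambda$ define
\[
\tau(\kappa):=\sup\big\{\tau<\tau_\infty:\ \|\Phi(\sigma,k)\|^2\leq k^\theta\ \text{ for all }\sigma\in[0,\tau]\text{ and all real }k>\kappa\big\}.
\]
This is a nondecreasing function of $\kappa$. By \eqref{tail0} and continuity,
\begin{equation}\label{tail}
\sum_{k_\alpha>\kappa}k_\alpha^2I_\alpha(\tau)\leq1\qquad\text{whenever }\tau\leq\tau(\kappa)\text{ and }\tau<\tau_\infty .
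\end{equation}

\begin{proposition}\label{barrier}
There is an absolute constant $\eps_0\in(0,1/20]$ such that, if $\eps\nu\leq\eps_0s$ and $\lambda$ is large enough, then $\tau(3\lambda)=\tau_\infty$.
\end{proposition}

\begin{proof}
Suppose that $\tau_*:=\tau(3\lambda)<\tau_\infty$. By \eqref{tail} and Lemma \ref{L2},
\begin{equation}\label{Vbudget}
\int_0^{\tau_*}V^2\leq C\lambda L .
\end{equation}

\smallskip\noindent{\bf Step 1: decomposition of time.}
Let $d_i:=2^{-i}\lambda$ for $0\leq i\leq N$, where $N$ is determined by $\sqrt\lambda\leq d_N<2\sqrt\lambda$. For $\kappa\in[2\lambda,3\lambda]$, the interval $[0,\tau(\kappa)]$ is the union of the consecutive intervals
\begin{align*}
\cT_0(\kappa)&:=[0,\tau(\kappa-d_0)],\\
\cT_i(\kappa)&:=[\tau(\kappa-2d_i),\tau(\kappa-d_i)]\qquad(1\leq i\leq N),\\
\cT_{N+1}(\kappa)&:=[\tau(\kappa-d_N),\tau(\kappa)].
\end{align*}
Put $d_{N+1}:=d_N$. For every continuous $g\geq0$ and every $i$,
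\begin{equation}\label{share}
\frac1\lambda\int_{2\lambda}^{3\lambda}\Big(\int_{\cT_i(\kappa)}g\Big)\mathrm d\kappa\leq\frac{d_i}\lambda\int_0^{\tau_*}g .
\end{equation}
For $i=0$ this is trivial. For $i\geq1$, the inner integral is an increment, over a step of length $d_i$, of the function $\kappa\mapsto\int_0^{\tau(\kappa)}g$. This function is nondecreasing on $[\lambda,3\lambda]$ and takes values in $[0,\int_0^{\tau_*}g]$, and \eqref{share} follows.

\smallskip\noindent{\bf Step 2: choice of the barrier.}
Let $i\leq N$. By \eqref{share} and \eqref{budget}, the average over $\kappa$ of $\int_{\cT_i}\rho_{d_i}$ is at most $2L/\lambda$. By \eqref{share} and \eqref{Vbudget}, the average of $\int_{\cT_i}V^2$ is at most $CLd_i$. By \eqref{Sdef} and the Cauchy-Schwarz inequality,
\[
\frac1\lambda\int_{2\lambda}^{3\lambda}S_{d_i}(\cT_i(\kappa))\,\mathrm d\kappa\leq CL\Big(\frac{d_i}\lambda+\sqrt{\frac{d_i}\lambda}\Big)\leq CL\,2^{-i/2}.
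\]
Similarly, the average of $\int_{\cT_{N+1}}|V|$ is at most $2\lambda^{-1/2}\int_0^{\tau_*}|V|\leq C\sqrt L$. We can therefore fix $\kappa\in[2\lambda,3\lambda]$ such that
\begin{equation}\label{good}
\sum_{i=0}^NS_{d_i}(\cT_i)\leq CL,\qquad\int_{\cT_{N+1}}|V|\leq C\sqrt L .
\end{equation}

\smallskip\noindent{\bf Step 3: amplification above the barrier.}
Take any test mode of frequency $k>\kappa$, and define $J_0,J,E,D$ with the cutoff $k_*:=\kappa-d_N$. For $i\leq N$ we have
\[
k-k_*\geq\sqrt\lambda\geq\sqrt{d_i},\qquad\min\{k_*,k-d_i\}\geq\kappa-d_i .
\]
By \eqref{tail}, Proposition \ref{step} applies with $d=d_i$ on every subinterval of $\cT_i$. Sum over $i$, and use \eqref{good} and $N+1\leq CL$. We find an absolute constant $C_1$ such that
\[
\frac ED(\tau)\leq e^{8}\,e^{C_1\eps L}\,\frac ED(0)\qquad\text{for }\tau\leq\tau(k_*).
\]
We now return from $E/D$ to $I$. At all times, \eqref{self} gives
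\[
D\leq J_0\leq m+\frac{k_*}{k-k_*}\sum_\alpha k_\alpha I_\alpha\leq C\sqrt\lambda .
\]
At $\tau=0$ we have $J_0\leq C$. Indeed, the modes with $k_\alpha\leq\lambda$ satisfy $k_\alpha\leq k-k_\alpha$, and the others are controlled by \eqref{tail0}. Hence \eqref{comp} yields
\[
I(\tau)\leq2D(\tau)\,\frac ED(\tau)\leq C\lambda^{1/2+C_1\eps\nu}I(0)\qquad\text{for }\tau\leq\tau(k_*).
\]
This holds for every test mode of frequency $k$, so it is a bound on $\|\Phi(\tau,k)\|^2$. On the last interval $\cT_{N+1}$ we use \eqref{gron} and \eqref{good}. Altogether,
\[
\|\Phi(\tau,k)\|^2\leq C\lambda^{1/2+C_1\eps\nu}e^{C\sqrt{\nu\log\lambda}}\qquad\text{for all }\tau\leq\tau(\kappa)\text{ and }k>\kappa .
\]

\smallskip\noindent{\bf Step 4: conclusion.}
Let $\eps_0:=\min\{1/20,1/(8C_1)\}$. Since $s\geq2$,
\[
\frac12+C_1\eps\nu\leq\frac12+\frac s8<2s-3=\theta .
\]
For large $\lambda$ we conclude that $\|\Phi(\tau,k)\|^2\leq k^\theta/2$ for all $\tau\leq\tau(\kappa)$ and $k>\kappa$. Now $\tau(\kappa)\leq\tau_*<\tau_\infty$, and $V$ is continuous. By \eqref{gron}, the bound $\|\Phi(\tau,k)\|^2\leq k^\theta$ persists slightly beyond $\tau(\kappa)$, uniformly in $k>\kappa$. This contradicts the definition of $\tau(\kappa)$.
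\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\eps_0$ be as in Proposition \ref{barrier}. Since $\nu\geq s$, we have $\eps\leq1/20$, as assumed in Section \ref{sec2}. Suppose that $T_*<\infty$. For large $\lambda$, Proposition \ref{barrier}, \eqref{tail} and \eqref{self} give
\[
\frac{\|u\|_{3/2}^2}p+p\|v\|_{1/2}^2=\sum_\alpha k_\alpha^2I_\alpha\leq7\lambda+1\qquad\text{on }[0,\tau_\infty).
\]
Thus the $X^{3/2}$ norm stays bounded up to $T_*$, contrary to the local theory. Hence $T_*=\infty$.

Negative times follow by changing $v_0$ into $-v_0$, which preserves all the assumptions. Uniqueness and the persistence of the $X^s$ regularity were recalled in Section \ref{sec2}. \qed

\subsection{Proof of Theorem \ref{gauss}}
Let $j=(l,0,\dots,0)$ with $l$ large, and let $\alpha,\beta$ be as in \eqref{wron}. The probability that $|v_\beta|\leq l^{-2s-2}$ is $O(l^{-2})$.

Condition on $v_\beta,u_\beta,v_\alpha$, and suppose that $|v_\beta|>l^{-2s-2}$. Then $u_\alpha v_\beta-u_\beta v_\alpha$ is Gaussian, with standard deviation at least a constant times $l^{-4s-2}$. The probability that its modulus is at most $l^{-4s-4}$ is again $O(l^{-2})$.

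By the Borel-Cantelli lemma, almost surely
\[
|M_j|\geq\tfrac12l^{-4s-3}\geq\tfrac12l^{-6s}\qquad\text{for all large }l .
\]
Almost every datum is therefore $6s$-nondegenerate, and Theorem \ref{main} applies with $\nu=6s$. \qed

\subsection{Proof of Corollaries \ref{shy} and \ref{small}}
Let $\mathcal N$ be the Borel set of data in $X^s$ that are not $6s$-nondegenerate. Let $\mu$ be the law of
\[
\Big(\sum_{l\geq1}l^{-s-1}g_l\cos(lx_1),\ \sum_{l\geq1}l^{-s}\tilde g_l\sin(lx_1)\Big)\in X^s,
\]
where $g_l,\tilde g_l$ are independent standard Gaussian variables. Every translate of $\mu$ satisfies the assumptions of Theorem \ref{gauss}. By the proof of that theorem, $\mu$ vanishes on all translates of $\mathcal N$. By Theorem \ref{main}, all data in $\cU^s\setminus\mathcal N$ generate global solutions. This proves Corollary \ref{shy}.

The assumptions of Corollary \ref{small} mean that $\psi'(0)>0$ and $\psi''(0)=0$. By continuity, \eqref{hyp} holds with $\eps=\eps_0/6$, $c=\psi'(0)$ and some $R>0$. For small $\delta$, the data under consideration belong to $\cU^s$, and Corollary \ref{shy} applies. \qed

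\end{document}
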